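\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\lev}{\operatorname{level}}

\title{The Price of Vertex Faults in Additive Spanners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An additive spanner is a sparse subgraph that preserves all distances up to an additive error. Without faults, $O(n^{4/3})$ edges suffice for constant error, and this exponent is optimal. The same exponent is known to suffice when $f$ edges may fail. When $f$ vertices may fail, the best exponent in previous work is $3/2$ for $f=1$ and tends to $2$ as $f$ grows. We show that $4/3$ is the right exponent for vertex faults as well.

First, we treat a fixed number of faults. For every fixed $f$ and $\delta>0$, every graph has a spanner with $O(n^{4/3+\delta})$ edges that tolerates $f$ vertex faults with additive error $O(f^3/\delta)$, independent of~$n$.

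Second, we treat an arbitrary number of faults, and obtain error $O(f\lg^4 n)$ with $O(n^{4/3}\lg^2 n+fn)$ edges. This bound follows from a restoration theorem. Every graph has $O(\lg^2 n)$ induced subgraphs such that, after any $f$ vertex faults, every shortest path is a concatenation of $O(f\lg^4 n)$ single edges and shortest paths of these subgraphs. The theorem makes any additive or near-additive spanner construction tolerant to vertex faults. Both results adapt the center-point argument that bounds the diameter of equilibria in cooperative network creation games.
\end{abstract}

\section{Introduction}

A basic task in \emph{network design} is to discard most links of a network while keeping its routes short. A subgraph that does so is a \emph{spanner} \cite{PS89}. A \emph{multiplicative} spanner lengthens each distance by a bounded factor. An \emph{additive} spanner lengthens it by a bounded number of hops, however far apart the endpoints are.

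Real networks lose links and nodes, and a spanner has discarded much of the redundancy that would compensate. A \emph{fault-tolerant} spanner must keep its guarantee after any $f$ failures, measured against the distances in what is left of the original network. There are two versions of the problem. In the \emph{edge} version, links fail. In the \emph{vertex} version, nodes fail together with all their links.

For additive spanners, the vertex version is much less understood. The reason is structural. After $f$ edge faults, every shortest path is a concatenation of at most $f+1$ shortest paths of the original graph \cite{ABKCM02}. Vertex faults admit no such statement. Take a long path and add one vertex adjacent to all of it. The original graph has diameter $2$, so after this vertex fails, the path splits into no fewer than $\Omega(n)$ original shortest paths. This leaves a basic question: do graphs have additive spanners that tolerate $f$ vertex faults and have $O(n^c)$ edges, for some $c<2$ that does not depend on~$f$?

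\paragraph{Previous work.}
Without faults, Aingworth et al.~\cite{ACIM99} obtain error $2$ with $\tilde O(n^{3/2})$ edges, and Baswana et al.~\cite{BKMP10} obtain error $6$ with $O(n^{4/3})$ edges. Abboud and Bodwin \cite{AB17} prove that $O(n^{4/3-\delta})$ edges force polynomial error.

For multiplicative spanners, vertex faults are well understood. Following Chechik et al.~\cite{CLPR10} and Dinitz and Krauthgamer \cite{DK11}, Bodwin and Patel \cite{BP19} obtain stretch $2k-1$ with $O(f^{1-1/k}n^{1+1/k})$ edges.

For additive spanners and $f$ edge faults, Braunschvig et al.~\cite{BCPS15} obtain error $O(f)$ with $O(fn^{4/3})$ edges.

For additive spanners and one vertex fault, Parter \cite{Par17} obtains error $2$ with $\tilde O(n^{5/3})$ edges and error $6$ with $\tilde O(n^{3/2})$ edges. Bil\`o et al.~\cite{BGGLP15} reduce the latter error to~$4$.

For additive spanners and any fixed number $f$ of vertex faults, Bodwin et al.~\cite{BGPV17} obtain error $2$ with $\tilde O(n^{2-1/(2^f+1)})$ edges. They also show that the error must grow with $f$ if the exponent is to stay away from~$2$. To our knowledge, no construction with error $n^{o(1)}$ has had an exponent below $3/2$ for one vertex fault, or an exponent bounded away from $2$ for all fixed~$f$.

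Related work studies fault-tolerant emulators, which need not be subgraphs \cite{BDN22}, and fault-tolerant spanners with mixed multiplicative and additive stretch \cite{PT26,PPT26}.

\paragraph{Our results.}
We answer the question affirmatively, with the optimal exponent.

First, for every fixed $f$ and $\delta>0$, we obtain error $O(f^3/\delta)$ with $O(n^{4/3+\delta})$ edges. Thus any constant number of vertex faults can be tolerated with constant error. By \cite{AB17}, the exponent $4/3$ cannot be lowered.

Second, for every $f$, we obtain error $O(f\lg^4 n)$ with $O(n^{4/3}\lg^2 n+fn)$ edges. The term $fn$ is necessary. At this size the error is optimal up to a polylogarithmic factor for all $f\le n^{1/2-\delta}$. The proof repairs the concatenation property of \cite{ABKCM02} for vertex faults, by allowing $O(\lg^2 n)$ induced subgraphs in place of the one original graph. It gives a general conversion, which also applies to near-additive spanners.

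We do not determine the best dependence on $f$ in the first result, nor whether its factor $n^\delta$ can be removed. Our constructions take $n^{O(f)}$ time, which is polynomial only for fixed~$f$.

The main idea comes from the work of Demaine, Hajiaghayi, Mahini, and Zadimoghaddam on cooperative network creation games \cite{DHMZ09}, which builds on \cite{DHMZ07}. Near a vertex, they greedily select \emph{center points} whose neighborhoods are disjoint. A somewhat larger ball around the vertex contains all these neighborhoods, so ball sizes multiply, and this can happen only a few times in a graph with $n$ vertices. In their game, center points are plentiful because a coalition would otherwise pay for a new link. In our setting, a harmful fault supplies them: if the fault is close to many places on a surviving shortest path, then these places are far apart once it has failed. We use this count twice, to rank the vertices so that a fault harms vertices of its own rank or higher in only a few places. In the second use, as in \cite{DHMZ09}, a coalition shares a price: the center points jointly pay for deleting a set of vertices.

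Several other ingredients have known origins. Vertex hierarchies for handling vertex faults appear in the connectivity oracles of Duan and Pettie \cite{DP20} and the distance oracles of Duan, Gu, and Ren \cite{DGR21}. Branching on the segment of a path that contains a fault is due to Chechik et al.~\cite{CCFK17}. Path buying is due to Baswana et al.~\cite{BKMP10}, and we use Knudsen's greedy form of it \cite{Knu14}. Charging a cut to the small sides that it creates is standard in expander decompositions, including length-constrained ones \cite{HRG22}.

Table~\ref{summary} compares the bounds. Section~\ref{few} proves the bound for few faults. Section~\ref{many} proves the restoration theorem and the bounds for many faults. Section~\ref{lower} proves lower bounds.

\begin{table}[t]
\centering
\begin{tabular}{llll}
\hline
Faults & Additive error & Number of edges & Reference\\
\hline
none & $6$ & $O(n^{4/3})$ & \cite{BKMP10}\\
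$f$ edges & $O(f)$ & $O(fn^{4/3})$ & \cite{BCPS15}\\
one vertex & $4$ & $\tilde O(n^{3/2})$ & \cite{BGGLP15}\\
$f$ vertices, $f$ fixed & $2$ & $\tilde O(n^{2-1/(2^f+1)})$ & \cite{BGPV17}\\
\hline
$f$ vertices, $f$ fixed & $O(f^3/\delta)$ & $O(n^{4/3+\delta})$ & Corollary~\ref{constant}\\
$f$ vertices, any $f$ & $O(f\lg^4 n)$ & $O(n^{4/3}\lg^2 n+fn)$ & Corollary~\ref{applications}\\
\hline
\end{tabular}
\caption{Upper bounds for additive spanners. The last two rows are new.}
\label{summary}
\end{table}

\section{Models}

Throughout, $G=(V,E)$ is an undirected, unweighted graph with $n\ge2$ vertices, and $d_G$ is its distance function.

\subsection{Fault-Free Model}

A spanning subgraph $H$ of $G$ is an \emph{$(\alpha,\beta)$-spanner} if
\[
d_H(u,v)\le\alpha\,d_G(u,v)+\beta
\]
for all $u,v$ in the same component of~$G$. When $\alpha=1$, we say that $H$ has \emph{error}~$\beta$.

\subsection{Vertex-Fault Model}

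Fix an integer $f\ge1$. A \emph{fault set} is a set $F\subseteq V$ with $|F|\le f$, and its elements are \emph{faults}. For any $Z\subseteq V$, write $G-Z$ for the subgraph induced by $V\setminus Z$. A spanning subgraph $H$ is an \emph{$f$-fault-tolerant $(\alpha,\beta)$-spanner} if $H-F$ is an $(\alpha,\beta)$-spanner of $G-F$ for every fault set~$F$.

\section{Preliminaries}

Let $s=\lceil\lg n\rceil$, where $\lg$ is the binary logarithm. Write $|Q|$ for the number of edges of a walk~$Q$. For $u\notin Z$, let $N_k(u;Z)$ be the set of vertices within distance $k$ of $u$ in $G-Z$.

We use one known result on fault tolerance, and only in Section~\ref{many}.

\begin{lemma}[\cite{BP19}]\label{mult}
For all integers $f,k\ge1$, every graph has an $f$-fault-tolerant $(2k-1,0)$-spanner with $O(f^{1-1/k}n^{1+1/k})$ edges. In particular, it has an $f$-fault-tolerant $(2s-1,0)$-spanner with $O(fn)$ edges.
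\end{lemma}

We also need a fault-tolerant form of the usual clustering step.

\begin{lemma}\label{cluster}
For every integer $\Delta\ge1$, there are a set of at most $(f+1)n/\Delta$ vertices, called \emph{anchors}, and a spanning subgraph $H_0$ with at most $(f+1+\Delta)n$ edges, with the following property. Each endpoint of each edge of $G$ that is not in $H_0$ is adjacent in $H_0$ to $f+1$ anchors.
\end{lemma}

\begin{proof}
Start with no anchors and no edges. Call a vertex \emph{open} while fewer than $f+1$ anchors have been assigned to it. As long as some non-anchor $v$ has at least $\Delta$ open neighbors, make $v$ an anchor, assign it to all its open neighbors, and add the corresponding edges. There are at most $(f+1)n$ assignments, and hence at most $(f+1)n/\Delta$ anchors.

Finally, add every edge that has an open endpoint. Every anchor is already joined to all its open neighbors, and every other vertex has fewer than $\Delta$ of them. So this step adds at most $\Delta n$ edges.
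\end{proof}

\section{Additive Spanners for Few Faults}\label{few}

In this section, we obtain an error independent of~$n$. We cut every surviving shortest path into a bounded number of pieces on which faults are easy to avoid, and then buy enough paths to approximate every such piece.

We begin by ranking the vertices. Fix an integer radius $\rho\ge0$. Given a fault set $F$, a fault $x\in F$ \emph{touches} a vertex $w\notin F$ if $G$ has a path of length at most $\rho$ from $x$ to $w$ whose only vertex in $F$ is~$x$.

Define $V=T_0\supseteq T_1\supseteq\cdots$ as follows. A vertex $x\in T_i$ belongs to $T_{i+1}$ if there are a fault set $F\ni x$ and $f+2$ vertices of $T_i$ that are touched by $x$ and are pairwise more than $2s\rho$ apart in $G-F$. We call these vertices \emph{center points} for~$x$. The sets $T_i$ depend only on $G$, $f$, and~$\rho$.

The first lemma shows that balls double from one set to the next, even after further faults.

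\begin{lemma}\label{growth}
Let $0\le i\le s+1$ and $x\in T_i$. Then $|N_{i\rho}(x;Z)|\ge2^i$ for every fault set $Z$ with $x\notin Z$. Consequently $T_{s+1}=\emptyset$.
\end{lemma}

\begin{proof}
We use induction on $i$; the case $i=0$ is trivial. Let $x\in T_{i+1}$ with $i\le s$. Take a fault set $F$ and center points $t_1,\dots,t_{f+2}\in T_i$ as in the definition. The sets $U_j=N_{s\rho}(t_j;F)$ are pairwise disjoint. Since $|Z|\le f$, at least two of them avoid~$Z$.

Consider such a set $U_j$. Apart from $x$, the path by which $x$ touches $t_j$ lies in~$U_j$. So do the shortest paths of $G-F$ from $t_j$ to the vertices of $N_{i\rho}(t_j;F)$. All these paths avoid $Z$, and therefore
\[
N_{i\rho}(t_j;F)\subseteq N_{(i+1)\rho}(x;Z).
\]
By induction, applied to $t_j$ and the fault set $F$, the left side has at least $2^i$ vertices. The two choices of $j$ give disjoint sets, so the right side has at least $2^{i+1}$ vertices. The last claim follows from $2^{s+1}>n$.
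\end{proof}

Let $\lev(v)\in\{0,\dots,s\}$ be the largest $i$ with $v\in T_i$. A vertex $w\notin F$ is \emph{$\rho$-exposed} to $F$ if it is touched by some fault $x\in F$ with $\lev(x)\le\lev(w)$. Both touching and levels refer here to the radius~$\rho$. No vertex is $0$-exposed.

Next we show that the exposed vertices of a shortest path lie in a few places.

\begin{lemma}\label{windows}
Let $P$ be a shortest path in $G-F$, for a fault set~$F$. The vertices of $P$ that are $\rho$-exposed to $F$ can be covered by at most $f(f+1)$ subpaths of $P$, called \emph{windows}, each of length at most $2s\rho$.
\end{lemma}

\begin{proof}
Fix $x\in F$ and let $i=\lev(x)$. Scan $P$ for vertices of $T_i$ that $x$ touches. Whenever we meet one that is not yet covered by a window for $x$, we start a window there and extend it for $2s\rho$ edges, or to the end of~$P$. The starting vertices are pairwise more than $2s\rho$ apart along $P$, and hence in $G-F$. If there were $f+2$ of them, they would be center points for $x$, contrary to $x\notin T_{i+1}$. So each fault needs at most $f+1$ windows.
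\end{proof}

The benefit of avoiding exposed vertices is that a short list of alternative routes suffices. The \emph{interior} of a walk is the sequence obtained by dropping its first and last entries.

\begin{lemma}\label{skew}
Fix $\rho$, an integer $L\ge1$, and two vertices $a,b$, possibly equal. For $1\le i\le m$, let $F_i$ be a fault set and let $Q_i$ be a walk from $a$ to $b$ in $G-F_i$. Suppose that
\begin{enumerate}
\item[\rm(a)] the interior of $Q_i$ has at most $L$ entries, none of them $\rho$-exposed to $F_i$, and
\item[\rm(b)] $F_i$ meets $Q_j$ whenever $j<i$.
\end{enumerate}
Then $m\le2B^f$, where $B=(s+1)\lceil L/(\rho+1)\rceil$.
\end{lemma}

\begin{proof}
We prove the following by induction on~$g$. If some set $Y$ avoids the interior of every $Q_i$, and $|F_i\setminus Y|\le g$ for every $i$, then $m\le1+B+\dots+B^g$. The lemma is the case $Y=\emptyset$ and $g=f$, since $B\ge2$.

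For $i>1$, the set $F_i$ meets $Q_1$ and avoids $a$ and~$b$. So it contains an interior vertex of $Q_1$, and this vertex is outside~$Y$. This settles the case $g=0$.

Let $g>0$. Cut the interior of $Q_1$ into at most $\lceil L/(\rho+1)\rceil$ consecutive \emph{cells} of at most $\rho+1$ entries each. For each $i>1$, choose a cell $C$ that meets $F_i$, and let $\ell$ be the highest level of a vertex in $C\cap F_i$. Give $i$ the label $(C,\ell)$. There are at most $B$ labels.

Fix a label $(C,\ell)$, and put
\[
Y'=Y\cup\{v\in C:\lev(v)\ge\ell\}.
\]
If $i$ has this label, then $|F_i\setminus Y'|\le g-1$. We claim that $Y'$ also avoids the interior of~$Q_i$. Otherwise some interior vertex $w$ of $Q_i$ lies in $C$ and has level at least~$\ell$. Follow $C$ from $w$ to the nearest entry $x\in F_i$. Then $x$ touches $w$, and $\lev(x)\le\ell\le\lev(w)$. So $w$ is exposed to $F_i$, contrary to~(a).

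By induction, each label is used at most $1+B+\dots+B^{g-1}$ times. Adding the index $1$ gives the claimed bound.
\end{proof}

We now combine several radii. Fix an integer $K\ge2$ and put $J=\lceil\log_K n\rceil-1$. Let $\rho_0=0$, and let $\rho_j=K^j$ for $1\le j\le J$. For $0\le j\le J$, a shortest path of $G-F$ is \emph{$j$-safe} for $F$ if it has length at most $2sK^{j+1}$ and none of its vertices is $\rho_j$-exposed to~$F$. It is \emph{safe} if it is $j$-safe for some~$j$. Every single edge of $G-F$ is $0$-safe.

\begin{lemma}\label{safe}
For every fault set $F$, every shortest path $P$ in $G-F$ is a concatenation of at most $4f(f+1)J+1$ safe paths.
\end{lemma}

\begin{proof}
For each $1\le j\le J$, take the windows of Lemma~\ref{windows} for the radius $\rho_j$, and call them $j$-windows. Mark every edge of $P$ that has exactly one endpoint in some window. At most $2f(f+1)J$ edges are marked, and each is a safe path by itself.

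Removing the marked edges leaves at most $2f(f+1)J+1$ subpaths. Let $S$ be one of them. Each window either contains $S$ or is disjoint from it. Let $j\ge0$ be the least index such that $S$ lies in a $(j+1)$-window, and let $j=J$ if $S$ lies in no window. In the first case $|S|\le2sK^{j+1}$ by Lemma~\ref{windows}. In the second case $|S|<n\le K^{J+1}$. If $j\ge1$, then $S$ is disjoint from all $j$-windows, so it has no $\rho_j$-exposed vertex. If $j=0$, no vertex is $\rho_j$-exposed. Thus $S$ is $j$-safe.
\end{proof}

It remains to approximate all safe paths with a sparse subgraph.

\begin{theorem}\label{fewthm}
For all integers $f\ge1$ and $K\ge2$, every graph has an $f$-fault-tolerant spanner with error at most $24f(f+1)\lceil\log_K n\rceil$ and with
\[
O\bigl(f^2s\,(6Ks^2)^{2f}\,n^{4/3}\bigr)
\]
edges.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{cluster} with $\Delta=\lceil n^{1/3}\rceil$, and start with $H=H_0$. Repeat the following round as long as possible. Choose a fault set $F$, an index $j$, and a $j$-safe path $S$ for $F$ whose endpoints are at distance more than $|S|+6$ in $H-F$. Add the edges of $S$ to~$H$.

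Each round adds an edge, so the process ends. At the end, every safe path is approximated with error at most~$6$. By Lemma~\ref{safe}, the error of $H$ is at most $6(4f(f+1)J+1)\le24f(f+1)(J+1)$, as claimed.

To bound the size, we charge the added edges to walks between anchors. Consider a round that adds $\mu\ge1$ edges, and let $H$ be the subgraph just before this round. Let $u$ be the vertex where the first missing edge of $S$ starts, and let $v$ be the vertex where the last one ends. The rest of $S$ is already in $H$, so
\begin{equation}\label{violated}
d_{H-F}(u,v)>d_{G-F}(u,v)+6.
\end{equation}
By Lemma~\ref{cluster}, there are anchors $a,b\notin F$ adjacent in $H_0$ to $u$ and $v$, respectively. Likewise, each of the $\mu$ vertices at which a missing edge starts is adjacent in $H_0$ to an anchor outside~$F$. A vertex outside $F$ has at most three neighbors on $S$, because $S$ is a shortest path in $G-F$. Hence we find at least $\mu/3$ distinct anchors $c\notin F$, each adjacent in $H_0$ to a vertex $w$ of $S$ between $u$ and $v$, inclusive.

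For each such $c$, consider the two walks
\[
Q'=(a,u,\dots,w,c)\qquad\text{and}\qquad Q''=(c,w,\dots,v,b),
\]
whose interiors follow~$S$. Call a walk \emph{new} if its endpoints are at distance greater than its length in $H-F$. At least one of $Q'$ and $Q''$ is new. Otherwise
\[
d_{H-F}(u,v)\le1+|Q'|+|Q''|+1=d_{G-F}(u,v)+6,
\]
contrary to~\eqref{violated}. Take a new walk $Q\in\{Q',Q''\}$, and file the \emph{record} $(Q,F)$ under the index $j$ and the ordered pair of endpoints of~$Q$. Within one round, an ordered pair receives at most two records, and we keep only one. So the round files at least $\mu/6$ records.

Every record $(Q,F)$ filed under $j$ has three properties.
\begin{enumerate}
\item The walk $Q$ avoids $F$. Its interior has at most $2sK^{j+1}+1$ entries, none of them $\rho_j$-exposed to~$F$.
\item The walk $Q$ is contained in $H$ from the end of its round onward.
\item The length $|Q|$ exceeds the distance between the endpoints of $Q$ in $G-F$ by at most~$4$. This holds because the interior of $Q$ is a shortest path in $G-F$.
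\end{enumerate}

Fix $j$ and an ordered pair of anchors. By the first property, the records filed under them satisfy condition~(a) of Lemma~\ref{skew}, with
\[
B\le(s+1)(2sK+1)\le6Ks^2.
\]
We apply that lemma twice.

First, list the records of one fixed length in the order in which they were filed. Each walk was new when it was filed, and all earlier walks of the list were in $H$ by then. So its fault set meets all the earlier walks, which is condition~(b). Hence there are at most $2B^f$ records of each length.

Second, fix a residue modulo~$5$. Take one record of each length that occurs with this residue, and list them by increasing length. If $(Q,F)$ is in the list, then every earlier walk has length at most $|Q|-5$. By the third property, such a walk cannot lie in $G-F$. So (b) holds again. Summing over the five residues, at most $10B^f$ lengths occur.

Thus each index and each ordered pair of anchors receive at most $20B^{2f}$ records. There are $J+1\le s$ indices and at most $(f+1)^2n^{4/3}$ ordered pairs. All rounds together therefore add at most
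\[
120\,s\,(f+1)^2(6Ks^2)^{2f}n^{4/3}
\]
edges. The subgraph $H_0$ has $O(fn+n^{4/3})$ edges.
\end{proof}

Choosing $K$ to be a small power of $n$ gives our first main result.

\begin{corollary}\label{constant}
For every fixed $f\ge1$ and $0<\delta\le1$, every graph has an $f$-fault-tolerant spanner with $O(n^{4/3+\delta})$ edges and error at most $24f(f+1)\lceil4f/\delta\rceil=O(f^3/\delta)$.
\end{corollary}

\begin{proof}
Take $K=\lceil n^{\delta/(4f)}\rceil$ in Theorem~\ref{fewthm}. Then $\log_K n\le4f/\delta$ and $K^{2f}\le4^fn^{\delta/2}$. For fixed $f$, the remaining factor in front of $n^{4/3}$ is polylogarithmic in~$n$.
\end{proof}

\section{General Spanners for Many Faults}\label{many}

The size in Theorem~\ref{fewthm} is exponential in~$f$. In this section, we remove this dependence, at the cost of a polylogarithmic factor in the error.

We again use center points, this time as a coalition. Each vertex of a set $T$ holds a budget that measures the sizes of its balls. A fault set that separates many nearby center points shrinks their balls, and together they pay to delete it from the graph. We stop when no such coalition remains.

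\begin{lemma}\label{coalition}
For every $T\subseteq V$ and every integer $\rho\ge1$, there is a set $X\subseteq V$ with $|X|\le|T|/4$ and the following property. For every fault set $F$, the set
\[
A_X(F)=\{t\in T\setminus(X\cup F): d_{G-X}(t,x)\le\rho\text{ for some }x\in F\setminus X\}
\]
is covered by fewer than $4fs$ balls of radius $4s\rho$ in $G-F$.
\end{lemma}

\begin{proof}
For $t\in T\setminus X$, define the budget
\[
\Phi_X(t)=\sum_{r=1}^s\lg|N_{2r\rho}(t;X)|,
\]
and put $\Phi_X(t)=0$ for $t\in T\cap X$. Budgets lie between $0$ and $s^2$, and they do not increase when $X$ grows.

Start with $X=\emptyset$. For each fault set $F$, greedily select a maximal set of center points in $A_X(F)$ that are pairwise more than $4s\rho$ apart in $G-F$. The balls of radius $4s\rho$ around them cover $A_X(F)$. If every $F$ has fewer than $4fs$ center points, we stop. Otherwise we take an $F$ with $m\ge4fs$ center points, replace $X$ by $X'=X\cup F$, and repeat.

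We claim that this step lowers the total budget by at least $4fs^2$. Assign each center point to a fault of $F\setminus X$ within distance $\rho$ of it in $G-X$. This divides the center points into at most $f$ groups. Let $C$ be a group, and let $g=|C|$.

Any two members of $C$ are within distance $2\rho$ in $G-X$. So for $t\in C$ and $1\le r\le s$, the ball $N_{2r\rho}(t;X)$ contains the balls $N_{2(r-1)\rho}(t';X')$ for all $t'\in C$. The latter balls are pairwise disjoint. By the inequality of arithmetic and geometric means,
\[
\lg|N_{2r\rho}(t;X)|\ \ge\ \lg g+\frac1g\sum_{t'\in C}\lg|N_{2(r-1)\rho}(t';X')|.
\]
Sum this over $t\in C$ and $1\le r\le s$. Using $|N_0(t';X')|=1$ and $\lg|N_{2s\rho}(t';X')|\le s$, we get
\[
\sum_{t\in C}\Phi_X(t)\ \ge\ sg\lg g-sg+\sum_{t\in C}\Phi_{X'}(t).
\]
By convexity, the sum of $g\lg g$ over the groups is at least $m\lg(m/f)\ge2m$. Hence the total budget drops by at least $sm\ge4fs^2$, which proves the claim.

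The total budget is initially at most $s^2|T|$. So there are at most $|T|/(4f)$ steps, and each adds at most $f$ vertices to~$X$.
\end{proof}

Say that a set $X$ \emph{isolates} a path $S$ from $F$ if $S$ avoids $X$, and every vertex of $F\setminus X$ is at distance more than $3|S|$ from $S$ in $G-X$. Applying Lemma~\ref{coalition} repeatedly at each scale gives a small family of sets that isolates almost everything.

\begin{theorem}\label{restoration}
For every graph $G$ and every $f$, there is a family $\mathcal X$ of at most $s^2$ vertex sets with the following property. For every fault set $F$, every shortest path $P$ in $G-F$ is a concatenation of pieces such that
\begin{enumerate}
\item[\rm(a)] each piece has length $2^j$ for some $0\le j<s$, and at most $273fs^3$ pieces have any one length, and
\item[\rm(b)] each piece of length at least $2$ is isolated from $F$ by some $X\in\mathcal X$.
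\end{enumerate}
\end{theorem}

\begin{proof}
For each $1\le j<s$, let $X_{j,0}=V$. Let $X_{j,i+1}$ be the set given by Lemma~\ref{coalition} for $T=X_{j,i}$ and $\rho=4\cdot2^j$. Then $|X_{j,i}|\le n/4^i$, so $X_{j,s}=\emptyset$. Let $\mathcal X$ consist of the sets $X_{j,i}$ with $1\le j<s$ and $1\le i\le s$.

Fix $F$ and $P$. A \emph{$j$-block} is a subpath of $P$ of length $2^j$ whose distance from the start of $P$ is a multiple of~$2^j$. For $j\ge1$, call a $j$-block \emph{bad} if no member of $\mathcal X$ isolates it from~$F$. We claim that there are at most $136fs^3$ bad $j$-blocks.

Let $S$ be a bad $j$-block, and let $i<s$ be the largest index such that $S$ meets $X_{j,i}$. Pick a vertex $t$ of $S$ in $X_{j,i}$, and put $X=X_{j,i+1}$. The block $S$ avoids $X$ but is not isolated by it. So some fault outside $X$ is within distance $3\cdot2^j$ of $S$ in $G-X$, and hence within distance $4\cdot2^j$ of~$t$. Thus $t\in A_X(F)$, for the terminal set $T=X_{j,i}$.

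By Lemma~\ref{coalition}, this set is covered by fewer than $4fs$ balls of radius $16s\cdot2^j$ in $G-F$. Because $P$ is a shortest path in $G-F$, its vertices in one ball lie on a subpath of length at most $32s\cdot2^j$. Such a subpath meets at most $32s+2\le34s$ of the $j$-blocks. There are $s$ choices of $i$, so the number of bad $j$-blocks is at most $s\cdot4fs\cdot34s=136fs^3$.

Now write $P$ as a concatenation of blocks of distinct lengths, longest first, following the binary expansion of $|P|<2^s$. As long as some piece is a bad block, split it into its two halves. The resulting pieces satisfy~(b). Each piece of length $2^j$ is either the initial block of that length or half of a bad $(j+1)$-block. So there are at most $1+272fs^3$ such pieces, which gives~(a).
\end{proof}

An isolated piece is a shortest path in $G-X$. Indeed, a shorter path between its endpoints in $G-X$ would avoid $F$, contradicting the choice of~$P$. This gives an analogue of the concatenation property of \cite{ABKCM02}.

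\begin{corollary}\label{concat}
For every graph $G$ and every $f$, there are $O(\lg^2 n)$ induced subgraphs of $G$ with the following property. For every fault set $F$, every shortest path in $G-F$ is a concatenation of $O(f\lg^4 n)$ paths, each a single edge or a shortest path in one of these subgraphs.
\end{corollary}

Isolation also protects paths that are only nearly shortest. We can therefore use any fault-free construction as a black box.

\begin{theorem}\label{blackbox}
Let $1\le\alpha\le2$ and $\beta\ge2$. Suppose that every induced subgraph of $G$ has an $(\alpha,\beta)$-spanner with at most $M$ edges. Then $G$ has an $f$-fault-tolerant $(\alpha,\,O(\beta f\lg^4 n))$-spanner with $O(M\lg^2 n+fn)$ edges.
\end{theorem}

\begin{proof}
Take the family $\mathcal X$ of Theorem~\ref{restoration}. For each $X\in\mathcal X$, let $H_X$ be an $(\alpha,\beta)$-spanner of $G-X$ with at most $M$ edges. Let $H$ be the union of these subgraphs and the $f$-fault-tolerant $(2s-1,0)$-spanner of Lemma~\ref{mult}. Then $H$ has the claimed size.

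Let $P$ be a shortest path in $G-F$, cut into pieces as in Theorem~\ref{restoration}. Consider a piece $S$ with $|S|\ge\beta$, and a set $X$ that isolates it. The subgraph $H_X$ joins the endpoints of $S$ by a path of length at most $\alpha|S|+\beta\le3|S|$. This path lies in $G-X$ and stays within distance $3|S|$ of $S$, so it avoids~$F$. There are at most $273fs^4$ such pieces.

The pieces shorter than $\beta$ have total length at most $2\beta\cdot273fs^3$, because their lengths are powers of two. By Lemma~\ref{mult}, we can replace each of them by a path in $H-F$ at most $2s-1$ times as long. Altogether, $H-F$ joins the endpoints of $P$ by a walk of length at most
\[
\alpha|P|+273fs^4\beta+1092fs^4\beta.\qedhere
\]
\end{proof}

We apply Theorem~\ref{blackbox} to three known constructions. Every graph with at most $n$ vertices has a spanner with error $6$ and $O(n^{4/3})$ edges \cite{BKMP10}, and a spanner with error $O(n^{0.403})$ and $\tilde O(n)$ edges \cite{TZ23}. For every fixed integer $k\ge1$ and fixed $0<\varepsilon\le1$, it also has a $(1+\varepsilon,O(1))$-spanner with $O(n^{1+1/(2^{k+1}-1)})$ edges \cite{ABP18}.

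\begin{corollary}\label{applications}
For every $f$, every graph has
\begin{enumerate}
\item[\rm(a)] an $f$-fault-tolerant spanner with error $O(f\lg^4 n)$ and $O(n^{4/3}\lg^2 n+fn)$ edges,
\item[\rm(b)] an $f$-fault-tolerant spanner with error $\tilde O(fn^{0.403})$ and $\tilde O(fn)$ edges, and
\item[\rm(c)] for every fixed $\varepsilon,\delta>0$, an $f$-fault-tolerant $(1+\varepsilon,O(f\lg^4 n))$-spanner with $O(n^{1+\delta}+fn)$ edges.
\end{enumerate}
\end{corollary}

\section{Lower Bounds}\label{lower}

In this section, we show how close our bounds are to optimal, first for spanners and then for the restoration theorem.

A fault-tolerant spanner is in particular a spanner. For every $\delta>0$, Abboud and Bodwin \cite{AB17} give a $\gamma>0$ and graphs on which $O(n^{4/3-\delta})$ edges force error $\Omega(n^\gamma)$. So the exponent $4/3$ is optimal in Corollary~\ref{constant}, and in Corollary~\ref{applications}(a) whenever $f=n^{o(1)}$.

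The term $fn$ is necessary for $f+1\le n/2$. In $K_{f+1,\,n-f-1}$, a vertex on the second side must keep all its edges. Otherwise, failing its remaining neighbors disconnects it in the spanner but not in the graph.

Next we bound the error. The proof is a simple variant of the approach of \cite{BGPV17}, in which faults select one edge from each of several dense gadgets.

\begin{theorem}
Let $n\ge4$ and $2\lg n\le f\le n$, and put $m=\lfloor f/(2\lg n)\rfloor$. There is an $n$-vertex graph in which every $f$-fault-tolerant spanner with error at most $m$ has at least $n^2/(128m)$ edges.
\end{theorem}

\begin{proof}
Let $N=2^h$ be the largest power of two with $4mN\le n$, so that $N>n/(8m)$. A \emph{gadget} consists of two complete binary trees of height $h$ and all $N^2$ \emph{middle edges} between their leaf sets. Its two roots are its entrance and its exit. Take $m$ gadgets, join the exit of each to the entrance of the next by an edge, and add isolated vertices to reach $n$ vertices.

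Suppose that a subgraph $H$ has fewer than $mN^2/2$ edges. Then more than $m/2$ gadgets have a middle edge missing from~$H$. In each of them, choose such an edge $e$. Fail the sibling of every non-root vertex on the two root-to-leaf paths that end at~$e$. This uses at most $2hm\le f$ faults.

In such a gadget, the only surviving path of length $2h+1$ from the entrance to the exit uses~$e$. The gadget is bipartite, so every other such path is at least two edges longer. Hence the error between the first entrance and the last exit exceeds~$m$. It follows that error at most $m$ requires at least $mN^2/2>n^2/(128m)$ edges.
\end{proof}

For $f\le n^{1/2-\delta}$, this number of edges is polynomially larger than the size in Corollary~\ref{applications}(a). At that size, the error is therefore optimal up to a polylogarithmic factor.

Finally, a constant number of subgraphs does not suffice in Corollary~\ref{concat}.

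\begin{theorem}
For all integers $f\ge1$ and $w\ge2$, there is a graph $G$ with at most $2w^f$ vertices and the following property. For every family $\mathcal X$ of fewer than $f$ vertex sets, there are a fault set $F$ and a shortest path $P$ in $G-F$ such that any partition of $P$ into single edges and shortest paths of the graphs $G-X$, $X\in\mathcal X$, has at least $(w-1)/2$ pieces.
\end{theorem}

\begin{proof}
Take a complete $w$-ary tree of height~$f$. Join each vertex to all its ancestors, and join the children of each vertex in a path.

Let $v_0$ be the root. Given $v_0,\dots,v_j$, let $\mathcal X_j$ be the family of sets in $\mathcal X$ that contain all of them. If some set in $\mathcal X_j$ misses a child of $v_j$, let $v_{j+1}$ be that child and continue. Then $|\mathcal X_{j+1}|<|\mathcal X_j|$, so the process stops at some $j<f$.

Let $F=\{v_0,\dots,v_j\}$, and let $P$ be the path on the children of~$v_j$. It is a shortest path in $G-F$ and has $w-1$ edges. Each $X\in\mathcal X_j$ contains all of~$P$. Each other $X\in\mathcal X$ misses a vertex of $F$, and that vertex is adjacent to all of~$P$. In either case, no subpath of $P$ with three or more edges is a shortest path in $G-X$.
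\end{proof}

Taking $w=\lceil\lg^6 n\rceil$ and $f=\lfloor\log_w(n/2)\rfloor$ shows that Corollary~\ref{concat} needs $\Omega(\lg n/\lg\lg n)$ subgraphs in general.

\begin{thebibliography}{99}

\bibitem{AB17} A.~Abboud and G.~Bodwin. The 4/3 additive spanner exponent is tight. \emph{J. ACM} 64(4), 2017.

\bibitem{ABP18} A.~Abboud, G.~Bodwin, and S.~Pettie. A hierarchy of lower bounds for sublinear additive spanners. \emph{SIAM J. Comput.} 47(6):2203--2236, 2018.

\bibitem{ABKCM02} Y.~Afek, A.~Bremler-Barr, H.~Kaplan, E.~Cohen, and M.~Merritt. Restoration by path concatenation: fast recovery of MPLS paths. \emph{Distributed Computing} 15(4), 2002.

\bibitem{ACIM99} D.~Aingworth, C.~Chekuri, P.~Indyk, and R.~Motwani. Fast estimation of diameter and shortest paths (without matrix multiplication). \emph{SIAM J. Comput.} 28(4), 1999.

\bibitem{BKMP10} S.~Baswana, T.~Kavitha, K.~Mehlhorn, and S.~Pettie. Additive spanners and $(\alpha,\beta)$-spanners. \emph{ACM Trans. Algorithms} 7(1), 2010.

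\bibitem{BGGLP15} D.~Bil\`o, F.~Grandoni, L.~Gual\`a, S.~Leucci, and G.~Proietti. Improved purely additive fault-tolerant spanners. In \emph{ESA}, 2015.

\bibitem{BDN22} G.~Bodwin, M.~Dinitz, and Y.~Nazari. Vertex fault-tolerant emulators. In \emph{ITCS}, 2022.

\bibitem{BGPV17} G.~Bodwin, F.~Grandoni, M.~Parter, and V.~Vassilevska Williams. Preserving distances in very faulty graphs. In \emph{ICALP}, 2017.

\bibitem{BP19} G.~Bodwin and S.~Patel. A trivial yet optimal solution to vertex fault tolerant spanners. In \emph{PODC}, 2019.

\bibitem{BCPS15} G.~Braunschvig, S.~Chechik, D.~Peleg, and A.~Sealfon. Fault tolerant additive and $(\mu,\alpha)$-spanners. \emph{Theoret. Comput. Sci.} 580, 2015.

\bibitem{CCFK17} S.~Chechik, S.~Cohen, A.~Fiat, and H.~Kaplan. $(1+\varepsilon)$-approximate $f$-sensitive distance oracles. In \emph{SODA}, 2017.

\bibitem{CLPR10} S.~Chechik, M.~Langberg, D.~Peleg, and L.~Roditty. Fault tolerant spanners for general graphs. \emph{SIAM J. Comput.} 39(7), 2010.

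\bibitem{DHMZ07} E.~D. Demaine, M.~Hajiaghayi, H.~Mahini, and M.~Zadimoghaddam. The price of anarchy in network creation games. In \emph{PODC}, 2007.

\bibitem{DHMZ09} E.~D. Demaine, M.~Hajiaghayi, H.~Mahini, and M.~Zadimoghaddam. The price of anarchy in cooperative network creation games. In \emph{STACS}, pages 301--312, 2009. arXiv:0902.1400.

\bibitem{DK11} M.~Dinitz and R.~Krauthgamer. Fault-tolerant spanners: better and simpler. In \emph{PODC}, 2011.

\bibitem{DGR21} R.~Duan, Y.~Gu, and H.~Ren. Approximate distance oracles subject to multiple vertex failures. In \emph{SODA}, 2021.

\bibitem{DP20} R.~Duan and S.~Pettie. Connectivity oracles for graphs subject to vertex failures. \emph{SIAM J. Comput.} 49(6), 2020.

\bibitem{HRG22} B.~Haeupler, H.~R\"acke, and M.~Ghaffari. Hop-constrained expander decompositions, oblivious routing, and distributed universal optimality. In \emph{STOC}, 2022.

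\bibitem{Knu14} M.~B.~T. Knudsen. Additive spanners: a simple construction. In \emph{SWAT}, 2014.

\bibitem{Par17} M.~Parter. Vertex fault tolerant additive spanners. \emph{Distributed Computing} 30(5), 2017.

\bibitem{PPT26} M.~Parter, E.~Popova, and E.~Tzalik. New fault-tolerant $(\alpha,\beta)$-spanners. arXiv:2610.33934, 2026.

\bibitem{PS89} D.~Peleg and A.~A. Sch\"affer. Graph spanners. \emph{J. Graph Theory} 13(1), 1989.

\bibitem{PT26} E.~Popova and E.~Tzalik. New greedy spanners and applications. arXiv:2603.17085, 2026.

\bibitem{TZ23} Z.~Tan and T.~Zhang. Almost-optimal sublinear additive spanners. In \emph{STOC}, 2023.

\end{thebibliography}

\end{document}
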